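\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hypo}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\GM}{\mathbb G}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sg}{\mathsf s}
\newcommand{\HS}{{\rm HS}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[GOE statistics for the Anderson Hamiltonian]{GOE statistics for the Anderson Hamiltonian\\ on the two-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the large eigenvalues of the Schr\"odinger operator with white noise potential on the square torus. For every fixed coupling constant we prove that, almost surely, the unfolded gaps have the same limiting distribution as those of a GOE matrix. The same conclusion holds, with the unfolding given by Weyl's law, when the coupling grows like a small power of the energy, that is, for a large square sample with weak disorder. As a corollary, the ratios of consecutive gaps follow the GOE law in both cases.
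\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}

Wigner proposed that the spacings between the energy levels of a complicated quantum system should be distributed like those of a large random matrix. For systems invariant under time reversal the reference model is the Gaussian Orthogonal Ensemble (GOE), whose spacings were computed by Gaudin and Mehta \cite{Meh}. Within random matrix theory this prediction is now well understood. We refer to \cite{Joh,ESY,TV,EY} for matrices with independent entries, to \cite{YY} for band matrices, and to \cite{BH} for a recent approach by loop equations.

Much less is known for Schr\"odinger operators. A random potential \cite{And} is expected to produce GOE statistics whenever it mixes many levels without localizing the eigenfunctions. See \cite{Efe} for diffusive samples, \cite{AG} for samples smaller than the mean free path, and \cite{BGS} for the corresponding conjecture in quantum chaos. Rigorous results mostly concern other regimes. Localization leads to Poisson statistics \cite{Mol,Min}, and critical one-dimensional models lead to a different family of point processes \cite{KVV,DL}. At weak disorder, delocalization estimates are proved in \cite{BDH}, but they do not resolve individual eigenvalues. The closest earlier results are those of Valk\'o and Vir\'ag \cite{VV} and of Sadel and Vir\'ag \cite{SV}. They obtain GOE statistics by transfer matrix methods, along suitable sequences of very long and thin boxes with vanishing disorder.

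Here we consider the Anderson Hamiltonian
$$H=-\Delta+g\,\xi\qquad\text{on }\mathbb T^2=\R^2/2\pi\Z^2,$$
where $\xi$ is a white noise and $g>0$. This operator was constructed by Allez and Chouk \cite{AC} (see also \cite{Lab,MZ}), and it satisfies Weyl's law \cite{Mou}. To our knowledge, the distribution of its gaps at high energy has not been determined.

We prove that this distribution is the GOE one. Our first result (Theorem \ref{thm:fixed}) concerns a single operator: the torus, the coupling and the sample of the noise are all fixed, and only the energy goes to infinity. In this situation the spectrum remembers the multiplicities of the Laplacian, and the gaps have to be unfolded accordingly. In our second result (Theorem \ref{thm:weak}) the coupling grows like a small power of the energy. The noise then mixes a large number of distinct eigenspaces, the arithmetic disappears from the statement, and the unfolding is the one given by Weyl's law. After rescaling, this is Wigner's prediction for a large square sample and a polynomial range of weak disorders. Both results concern samples which are smaller than the mean free path. We do not reach the diffusive regime.

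The proof starts from a classical observation, used for instance in \cite{Zyg}: a parallelogram inscribed in a circle is a centered rectangle. For most radii this remains true for the lattice points of a thin annulus. Hence the matrix elements of the potential between the corresponding plane waves are as independent as time reversal allows. Two Schur complements then reduce $H$, up to errors much smaller than the gaps, to a finite Gaussian matrix with an independent deformation.

A second step is needed because this is not a deformed GOE matrix. Since all plane waves have the same modulus, the noise does not reach the diagonal. In addition, the deformation depends on the spectral parameter. We deal with both issues in Theorem \ref{thm:matrix}. Its proof combines the random characteristics of von Soosten and Warzel \cite{vSW} with the theorem of Landon and Yau \cite{LY} on matrices with a small Gaussian component.

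We now give the precise statements.

\section{Statement of the results}

Let $(\xi_q)_{q\in\Z^2\setminus\{0\}}$ be centered complex Gaussian variables with $\xi_{-q}=\bar\xi_q$. Their real and imaginary parts have variance $1/2$ and are independent up to this constraint. We set $\xi_0:=0$, since the zero mode only translates the spectrum. Define
$$H_K:=-\Delta+V_K+c_K,\qquad V_K(x):=g\sum_{|q|\le K}\xi_q\,e^{iq\cdot x},\qquad c_K:=g^2\sum_{0<|q|\le K}|q|^{-2}.$$
The Anderson Hamiltonian $H$ is the limit of $H_K$ as $K\to\infty$. Its construction is recalled in Section \ref{sect:app}. We use the following notation.
\begin{itemize}
\item[-] $\lambda_1(A)\le\lambda_2(A)\le\cdots$ are the eigenvalues of a self-adjoint operator $A$, and $n_-(A)$ is the number of negative ones. We write $\lambda_j:=\lambda_j(H)$.
\item[-] An integer $m\ge1$ is fixed, and $\mathbf s_j:=(\lambda_{j+1}-\lambda_j,\ldots,\lambda_{j+m}-\lambda_{j+m-1})$.
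\item[-] $n_1\le n_2\le\cdots$ are the eigenvalues of $-\Delta$, and $r(n):=\#\{k\in\Z^2:|k|^2=n\}$.
\item[-] $\rho_{\rm sc}(x):=\frac1{2\pi}\sqrt{(4-x^2)_+}$ is the semicircle density. An $N\times N$ GOE matrix has entries of variance $(1+\delta_{xy})/N$.
\item[-] $\GM_m$ is the Gaudin--Mehta law on $(0,\infty)^m$. It is the limit law of $m$ consecutive gaps of a GOE matrix at a given index in the bulk, multiplied by $N$ times the local density. It does not depend on the index \cite{Meh,EY}.
\end{itemize}
Given $j$, write $j=\#\{k:|k|^2<n_j\}+i$ with $1\le i\le r(n_j)$. Let $\gamma_j$ be the quantile of order $(i-\frac12)/r(n_j)$ of the semicircle law, and set
\begin{equation}\label{eq:unfold}
\varrho_j:=g^{-1}\sqrt{r(n_j)}\,\rho_{\rm sc}(\gamma_j).
\end{equation}

\begin{thm}\label{thm:fixed}
Fix $g>0$. Then, almost surely,
$$\frac1J\sum_{j=1}^J\delta_{\varrho_j\mathbf s_j}\longrightarrow\GM_m\qquad\text{weakly as }J\to\infty.$$
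\end{thm}

\begin{thm}\label{thm:weak}
Let $0<\delta\le\delta_0:=10^{-4}$, and assume that $g=g(J)$ satisfies $J^\delta\le g\le J^{\delta_0}$. Then
$$\frac1J\sum_{J<j\le2J}\delta_{\pi\mathbf s_j}\longrightarrow\GM_m\qquad\text{weakly in probability as }J\to\infty.$$
\end{thm}

\begin{rem}{\rm
By scaling, Theorem \ref{thm:weak} describes the spectrum at energies of order one on a square torus of side $\mathcal L$, with a white noise of strength between $\mathcal L^{-1+2\delta}$ and $\mathcal L^{-1+2\delta_0}$. At strength $\mathcal L^{-1}$ the matrix elements of the noise are of the order of the mean level spacing. We have not tried to optimize $\delta_0$.}
\end{rem}

The first part of the next statement involves no unfolding. The second part shows that, for fixed $g$, the unfolding by Weyl's law would give a degenerate limit.

\begin{cor}\label{cor:ratio}
Let $(s_1,s_2)$ have law $\GM_2$.
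\begin{itemize}
\item[(1)] In the setting of either theorem, the empirical distribution of the ratios $\frac{\lambda_{j+2}-\lambda_{j+1}}{\lambda_{j+1}-\lambda_j}$ converges to the law of $s_2/s_1$.
\item[(2)] For fixed $g$ and $\varepsilon>0$, almost surely, the indices $j$ such that
$$(\log j)^{-\frac{\log2}2-\varepsilon}\le\lambda_{j+1}-\lambda_j\le(\log j)^{-\frac{\log2}2+\varepsilon}$$
have density one.
\end{itemize}
\end{cor}

Both theorems rely on a result about finite matrices. For $N$ even, let $W$ be the matrix obtained from an $N\times N$ GOE matrix by setting to zero its $N/2$ diagonal blocks of size $2\times2$. We write $\mm_A(z):=N^{-1}\Tr(A-z)^{-1}$.

\begin{thm}\label{thm:matrix}
Fix $b\in(0,10^{-2}]$ and $c_0\in(0,1)$. Let $T,\theta,E_0,\rho$ and the index $i$ depend on $N$, with
$$T\ge N^{-1/10},\qquad N^b\sqrt T\le\theta\le N^{-b},\qquad|E_0|\le3,\qquad c_0\le\rho\le c_0^{-1}.$$
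Let $A(e)$, $|e-E_0|\le\theta$, be deterministic real symmetric matrices such that, uniformly in $e$:
\begin{itemize}
\item[(a)] $\|A(e)\|\le3$ and $\|A(e)-A(e')\|\le N^{-b}|e-e'|$.
\item[(b)] $|\lambda_{i'}(A(e))-E_0|\le\theta/10$ for $i\le i'\le i+m$.
\item[(c)] For $|E-E_0|\le\theta$ we have $c_0\le\Im\mm_{A(e)}(E+i\eta)\le c_0^{-1}$ if $N^{-b}T\le\eta\le20$, and $\Im\mm_{A(e)}(E+i\eta)=\pi\rho+o(1)$ uniformly if $N^{-b}T\le\eta\le N^bT$.
\end{itemize}
Then, with probability $1-o(1)$, each equation
$$\lambda_{i'}\bigl(A(e)+\sqrt T\,W\bigr)=e,\qquad i\le i'\le i+m,$$
has a unique solution $e_{i'}$. Moreover $N\rho\,(e_{i+1}-e_i,\ldots,e_{i+m}-e_{i+m-1})$ converges in law to $\GM_m$.
\end{thm}

This result is proved in Section \ref{sect:matrix}. Sections \ref{sect:lattice} and \ref{sect:reduction} reduce $H$ to a matrix of this type, and Theorems \ref{thm:fixed} and \ref{thm:weak} are deduced in Section \ref{sect:univ}.

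\section{Study of the lattice points}\label{sect:lattice}

We consider the indices $j$ with $X<n_j\le2X$, where $X$ is large, and we set $L:=\log X$. The two theorems are proved together, with different choices of three parameters $M,a,h$.

\begin{hypo}\label{hypo}
One of the following holds.
\begin{itemize}
\item[(I)] $g$ is fixed, $M:=L$, $a:=L^{0.45}$ and $h:=L^{0.4}$.
\item[(II)] $X^\delta\le g\le2X^{\delta_0}$, $M:=g$, $a:=g^{2.1}$ and $h:=g^{2.08}$.
\end{itemize}
In both cases $\Lambda:=M^{200}$.
\end{hypo}

Constants may depend on $m$, on $g$ in case (I), and on $\delta$ in case (II). We shall often use that $r(n)=O(n^\varepsilon)$ for every $\varepsilon>0$, and that $\sum_{n\le x}r(n)\sim\pi x$.

We say that an integer $n\in(X,2X]$ with $r(n)>0$ is \emph{good} if it has the following three properties.
\begin{itemize}
\item[(G1)] $\sum_{|\ell|\le X}r(n+\ell)/(1\vee|\ell|)\le M^3$.
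\item[(G2)] Let $\mathcal R_n:=\{k\in\Z^2:||k|^2-n|\le M^{400}\}$. If $k_1,\ldots,k_4\in\mathcal R_n$ and $k_1-k_2=k_3-k_4\ne0$, then $(k_3,k_4)$ is either $(k_1,k_2)$ or $(-k_2,-k_1)$.
\item[(G3)] In case (I),
$$L^{0.68}\le r(n)\le L^{0.7},\qquad r(n+\ell)=0\ \text{ for }0<|\ell|\le a,\qquad\sum_{0<|\ell|\le\Lambda}\frac{r(n+\ell)}{|\ell|}\le L^{0.01}.$$
In case (II), every interval $I\subset[n-a,n+a]$ with $|I|\ge g^{1.95}$ satisfies
$$\Bigl|\sum_{p\in I}r(p)-\pi|I|\Bigr|\le g^{-0.01}|I|.$$
\end{itemize}

\begin{lem}\label{lem:good}
The sum of $r(n)$ over the integers $n\in(X,2X]$ which are not good is $o(X)$.
\end{lem}

\begin{proof}
We begin with (G2). Set $\Lambda':=M^{400}$ and assume that $k_1,\ldots,k_4$ violate it. Then
$$u_1:=k_1-k_2,\qquad u_2:=k_1-k_3,\qquad u_3:=k_1+k_4$$
are all nonzero. The vectors $2k_1,2k_2,2k_3,2k_4$ are equal to
$$u_3+u_1+u_2,\qquad u_3-u_1+u_2,\qquad u_3+u_1-u_2,\qquad u_3-u_1-u_2.$$
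Hence $2u_1\cdot u_2=|k_1|^2-|k_2|^2-|k_3|^2+|k_4|^2$, and similarly for the other two products. It follows that $|u_\alpha\cdot u_\beta|\le2\Lambda'$ for $\alpha\ne\beta$. Among three lines in the plane, two make an angle at most $\pi/3$. Therefore one of our vectors, say $u$, has length at most $4\Lambda'$, and $|2k_1\cdot u|\le20\Lambda'^2$. There are $O(\Lambda'^2)$ choices for $u$, then $O(\Lambda'^2\sqrt X)$ for $k_1$, and then $O(\Lambda')$ for $n$. So (G2) fails for $O(\Lambda'^5\sqrt X)=O(X^{0.7})$ integers, which is enough.

\smallskip
$\bullet$ \emph{Case} (I). The function $r/4$ is multiplicative and bounded by the divisor function $\tau$. It equals $2$ at the primes $p\equiv1$ and $0$ at the primes $p\equiv3$ modulo $4$. Shiu's bound for multiplicative functions \cite{Shi} gives $\sum_{n\le2X}r(n)^{1+s}\le C_sXL^{2^s-1}$ for $|s|<1$. Applying Markov's inequality with small $s$ of both signs, we get
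\begin{equation}\label{eq:typical}
\sum_{X<n\le2X}r(n)\,\mathbf 1_{r(n)\notin[L^{\log2-\varepsilon},\,L^{\log2+\varepsilon}]}=o(X)\qquad\forall\,\varepsilon>0.
\end{equation}
Note that $0.68<\log2<0.7$.

Next we use the following sieve bound of Holowinsky \cite{Hol}. If $f_1,f_2$ are multiplicative with $0\le f_\alpha\le\tau$, and $0<|\ell|\le x$, then
$$\sum_{n\le x}f_1(n)f_2(n+\ell)\le C_\varepsilon\frac{\tau(|\ell|)\,x}{(\log x)^{2-\varepsilon}}\prod_{p\le x}\Bigl(1+\frac{f_1(p)}p\Bigr)\Bigl(1+\frac{f_2(p)}p\Bigr).$$
For $0<|\ell|\le X$ it gives
$$\sum_{X<n\le2X}r(n)r(n+\ell)\le C_\varepsilon\tau(|\ell|)XL^\varepsilon,\qquad\sum_{X<n\le2X}r(n)\mathbf 1_{r(n+\ell)>0}\le C_\varepsilon\tau(|\ell|)XL^{\varepsilon-1/2}.$$
Since $\sum_{\ell\le y}\tau(\ell)=O(y\log y)$ and $\sum_{\ell\le y}\tau(\ell)/\ell=O(\log^2y)$, property (G1) and the rest of (G3) follow from Markov's inequality.

\smallskip
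$\bullet$ \emph{Case} (II). Here (G1) is a consequence of $r(n)=O(n^\varepsilon)$. Let $\mathcal P(x):=\sum_{p\le x}r(p)-\pi x$. We claim that
\begin{equation}\label{eq:short}
\int_{X/2}^{3X}|\mathcal P(x+U)-\mathcal P(x)|^2\,dx\le C_\varepsilon X^{1+\varepsilon}U\qquad\text{for }1\le U\le\sqrt X.
\end{equation}
We recall the standard argument (compare with \cite{Jut}). For $x$ of order $X$, the truncated Voronoi formula \cite[Chapter 13]{Ivi} reads
$$\mathcal P(x)=-\frac{x^{1/4}}\pi\sum_{1\le p\le X}\frac{r(p)}{p^{3/4}}\cos\Bigl(2\pi\sqrt{px}+\frac\pi4\Bigr)+O(X^\varepsilon).$$
By \cite{MV}, $\int_{X/2}^{4X}|\sum_{p\le X}b_pe^{2\pi i\sqrt{px}}|^2dx\le CX\sum|b_p|^2$. Hence the terms with $p>X/U^2$ have a squared $L^2$ norm $O(X^{1+\varepsilon}U)$. The derivative of the remaining sum has a squared $L^2$ norm $O(X^{1+\varepsilon}/U)$. This proves \eqref{eq:short}.

Take $U:=\lfloor g^{1.9}\rfloor$. By Chebyshev's inequality and a union bound, for all but $O(X^{1+\varepsilon}g^{-1.5})$ integers $n$, the sum of $r$ over each interval $(n+pU,n+(p+1)U]$ with $|p|\le a/U+1$ is within $g^{-0.1}U$ of $\pi U$. This implies (G3).
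\end{proof}

In the Fourier basis, $V:=V_K$ has entries $V_{kl}=g\,\xi_{k-l}\mathbf 1_{|k-l|\le K}$. We shall also use the real basis formed by the normalized functions $\cos(k\cdot x)$ and $\sin(k\cdot x)$, in which $-\Delta$ is still diagonal.

\begin{lem}\label{lem:indep}
Let $n$ be good and $K\ge X$. In the real basis, the restriction of $V/g$ to $\mathcal R_n$ is a real symmetric matrix made of $2\times2$ blocks indexed by the pairs $\pm k$. Up to symmetry these blocks are independent. Each off-diagonal block has four independent standard Gaussian entries, and the diagonal block of $\pm k$ has norm $|\xi_{2k}|$.
\end{lem}

\begin{proof}
By (G2), $\xi_{k-l}$ and $\xi_{k'-l'}$ are independent unless $\{k',l'\}=\pm\{k,l\}$. For $l\ne\pm k$, the block $(\pm k,\pm l)$ has entries $\Re\xi_{k-l}\pm\Re\xi_{k+l}$ and $\pm\Im\xi_{k-l}-\Im\xi_{k+l}$. The diagonal block of $\pm k$ has diagonal entries $\pm\Re\xi_{2k}$ and off-diagonal entry $-\Im\xi_{2k}$.
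\end{proof}

\section{Reduction to a finite matrix}\label{sect:reduction}

Fix a good integer $n$ and set $K:=2^{\lceil M^2\rceil}$. With $d_k:=|k|^2-n$, we split $\Z^2$ into
$$S:=\{|d_k|\le a\},\qquad Q:=\{a<|d_k|\le\Lambda\},\qquad F:=\{|d_k|>\Lambda\},$$
and we set $P:=S\cup Q$, $N:=\#S$ and $i_n:=\#\{k:d_k<-a\}$. Let $D$, $w$ and $\sg$ be the diagonal matrices with entries $d_k$, $(1\vee|d_k|)^{-1/2}$ and ${\rm sign}(d_k)$. Subscripts denote restrictions to the above sets. Define
$$\sB:=w_QV_{QQ}w_Q,\qquad\sC:=w_QV_{QS},\qquad\mathcal E_n:=\bigl\{\|\sB\|\le1/4,\ \|\sC\|^2\le a/8\bigr\}.$$
On $\mathcal E_n$, for $|\mu|\le h$, we set
\begin{equation}\label{eq:eff}
R(\mu):=-\sC^*\bigl(\sg_Q+\sB-\mu w_Q^2\bigr)^{-1}\sC,\qquad\mathcal A(\mu):=D_S+V_{SS}+R(\mu).
\end{equation}
Since $h\le a/4$, the inverse has norm at most $2$. Hence
\begin{equation}\label{eq:R}
\|R(\mu)\|\le2\|\sC\|^2,\qquad\|R'(\mu)\|\le4\|\sC\|^2/a\le1/2.
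\end{equation}
In particular, the equation $\lambda_i(\mathcal A(\mu))=\mu$ has at most one solution in $[-h/2,h/2]$. When it exists we denote it by $\nu_i$. All these objects depend only on $V_{PP}$.

\begin{prop}\label{prop:reduction}
There exist a deterministic number $\tau_n=n+O(M^5)$ and an event $\mathcal F_n$ of probability $1-O(M^{-6})$ such that, on $\mathcal E_n\cap\mathcal F_n$, whenever $\nu_i$ exists,
$$\bigl|\lambda_{i_n+i}(H_K)-\tau_n-\nu_i\bigr|\le M^{-18}.$$
\end{prop}

\begin{proof}
If $|d_l|>X$ then $|d_l|\ge|l|^2/3$. Combining this with (G1) and $\log K=O(M^2)$, we obtain
\begin{equation}\label{eq:sums}
\sum_{l\in P}w_l^2\le M^3,\qquad\sup_k\sum_{|l-k|\le K}w_l^2\le CM^3,\qquad\sum_{l\in F}w_l^4\le\frac{CM^3}\Lambda.
\end{equation}
Recall also that $g\le M$.

\smallskip
$\bullet$ \emph{Estimates on the far modes.} Set $\sB_F:=w_FV_{FF}w_F$ and $\sC_F:=w_FV_{FP}w_P$. Since $\E\xi_q\xi_{q'}$ vanishes unless $q'=-q$, the operator $\E\sB_F^2$ is diagonal. By \eqref{eq:sums} it is at most $CM^5w_F^2$. Wick's formula and the inequality $\Tr(ABAB)\le\Tr(A^2B^2)$ for self-adjoint $A,B$ give
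$$\E\Tr\sB_F^4\le3\Tr(\E\sB_F^2)^2\le CM^{13}/\Lambda.$$
Also, $\E\|\sC_F\|_\HS^2\le CM^8$.

The matrix $Z:=\sC_F^*\sg_F\sC_F$ has entries $Z_{kk'}=w_kw_{k'}\sum_{l\in F}V_{kl}V_{lk'}/d_l$. Its expectation is diagonal, with entries $g^2w_k^2\sum_{l\in F,\,|l-k|\le K}1/d_l$. Define
$$\sigma:=g^2\sum_{l\in F,\,|l|\le K}\frac1{d_l}=O(M^5).$$
For $k\in P$, the two ranges of summation differ by $O(K\sqrt X)$ points, at which $d_l$ is of order $K^2$. Thus $\|\E Z-\sigma w_P^2\|\le Cg^2\sqrt X/K$. In the variance of $Z_{kk'}$, Wick's formula pairs $l$ either with itself or with $k+k'-l$. By the Cauchy--Schwarz inequality this variance is at most $2g^4w_k^2w_{k'}^2\sum_{l\in F}w_l^4$, so that $\E\|Z-\E Z\|_\HS^2\le CM^{13}/\Lambda$.

By Markov's inequality, the event
$$\mathcal F_n:=\bigl\{\|\sB_F\|\le M^{-40},\ \|\sC_F\|^2\le M^{14},\ \|Z-\sigma w_P^2\|\le M^{-40}\bigr\}$$
has probability $1-O(M^{-6})$. We set $\tau_n:=n+c_K-\sigma$.

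\smallskip
$\bullet$ \emph{Elimination of $F$.} Let $|\mu|\le h$ and $e:=\mu-\sigma$, so that $H_K-\tau_n-\mu=D+V-e$. This operator has the same number of negative eigenvalues as the bounded operator $w(D+V-e)w$.

On $\mathcal F_n$, the $F$-block of the latter is $\sg_F+\sB_F-ew_F^2=\sg_F+O(M^{-40})$. It has $\#\{k:d_k<-\Lambda\}$ negative eigenvalues, and its inverse is $\sg_F+O(M^{-40})$. The corresponding Schur complement is therefore
$$w_P(D_P+V_{PP}-e)w_P-Z+O(M^{-26})=w_P(D_P+V_{PP}-\mu)w_P+O(M^{-26}).$$

\smallskip
$\bullet$ \emph{Elimination of $Q$.} We multiply the last matrix on both sides by $w_S^{-1}\oplus{\rm Id}_Q$. Since $a\le M^3$, the result is
$$\begin{pmatrix}D_S+V_{SS}-\mu&\sC^*\\ \sC&\sg_Q+\sB-\mu w_Q^2\end{pmatrix}+O(M^{-23}).$$
On $\mathcal E_n$ the $Q$-block has a bounded inverse and $\#\{k\in Q:d_k<0\}$ negative eigenvalues. The Schur complement is $\mathcal A(\mu)-\mu+O(M^{-20})$, because $\|\sC\|^2\le M^3$. The number of negative eigenvalues is additive under Schur complements, so
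$$n_-(H_K-\tau_n-\mu)=i_n+n_-\bigl(\mathcal A(\mu)-\mu+O(M^{-20})\bigr).$$
By \eqref{eq:R}, the function $\lambda_i(\mathcal A(\mu))-\mu$ decreases with slope at least $1/2$. Hence the right hand side is at least $i_n+i$ at $\mu=\nu_i+M^{-18}$, and less than $i_n+i$ at $\mu=\nu_i-M^{-18}$. This proves the result.
\end{proof}

\section{Universality results}\label{sect:univ}

We first record two elementary tools. The matrix Khintchine inequality \cite{Tro} states that a centered Gaussian self-adjoint matrix $\mathsf X$ of size $d\ge2$ satisfies $\E\|\mathsf X\|^2\le C\log d\,\|\E\mathsf X^2\|$. Since $\#P\le M^3\Lambda$, it implies that for nonnegative diagonal matrices $u,v$ supported on $P$,
\begin{equation}\label{eq:khin}
\E\|uVv\|^2\le Cg^2\log M\,\bigl(\|u\|_\HS^2\|v\|^2+\|u\|^2\|v\|_\HS^2\bigr).
\end{equation}
Next, let $A,B$ be self-adjoint matrices and $u:=(|A-e|+\eta)^{-1/2}$ with $\eta>0$. If $\|uBu\|\le\alpha<1$, then
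\begin{equation}\label{eq:minmax}
|\lambda_i(A+B)-\lambda_i(A)|\le\alpha\bigl(|\lambda_i(A)-e|+\eta\bigr)\qquad\forall\,i.
\end{equation}
Indeed, $A+B$ lies between the two matrices $A\pm\alpha(|A-e|+\eta)$, and the functions $x\mapsto x\pm\alpha(|x-e|+\eta)$ are increasing.

Fix $\kappa\in(0,1/2)$. We call an index $j$ \emph{admissible} if $n=n_j$ is good and if, in case (I), $i:=j-i_n$ belongs to $[\kappa N,(1-\kappa)N]$. In case (II) we put $\varrho_j:=\pi$ instead of \eqref{eq:unfold}.

\begin{lem}\label{lem:block}
Uniformly over admissible indices $j=i_n+i$, with probability $1-o(1)$ the event $\mathcal E_n$ holds and $\nu_i,\ldots,\nu_{i+m}$ exist. Moreover $\varrho_j(\nu_{i+1}-\nu_i,\ldots,\nu_{i+m}-\nu_{i+m-1})$ converges in law to $\GM_m$.
\end{lem}

\begin{proof}
It suffices to argue along an arbitrary sequence of admissible indices. By Lemma \ref{lem:indep},
$$V_{SS}=g\sqrt N\,W+V^\circ,$$
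where $V^\circ$ is block diagonal and $W$ is independent of $(V^\circ,\sB,\sC)$. With probability $1-o(1)$ we have $\|V^\circ\|\le g\log N$. We condition on $(V^\circ,\sB,\sC)$ and check the assumptions of Theorem \ref{thm:matrix} with $b=10^{-3}$.

\smallskip
$\bullet$ \emph{Case} (I). By (G3), $D_S=0$, $N=r(n)\in[L^{0.68},L^{0.7}]$ and $\|w_Q\|_\HS^2\le L^{0.01}$. Also $\|w_Q\|^2\le L^{-0.45}$. By \eqref{eq:khin}, with probability $1-o(1)$ we have $\|\sB\|\le L^{-0.2}$ and $\|\sC\|^2\le L^{0.26}$. Then $\mathcal E_n$ holds, and by \eqref{eq:R} the matrix
$$\tilde R(e):=\frac{V^\circ+R(g\sqrt N\,e)}{g\sqrt N},\qquad|e|\le3,$$
has norm at most $N^{-1/10}$ and is $N^{-1/4}$-Lipschitz in $e$.

Set $T:=N^{-1/20}$ and $\theta:=N^{-1/100}$. We write $W=\sqrt{1-T}\,W_0+\sqrt T\,W_1$, where $W_0,W_1$ are independent copies of $W$, and we condition also on $W_0$. Then
$$\frac{\mathcal A(g\sqrt N\,e)}{g\sqrt N}=A(e)+\sqrt T\,W_1,\qquad A(e):=\tilde R(e)+\sqrt{1-T}\,W_0.$$
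With probability $1-o(1)$, $W_0$ is within $N^{-1/3}$ in norm of a GOE matrix, and the eigenvalues of the latter are within $N^{-1/3}$ of the semicircle quantiles \cite{EYY}. So the eigenvalues of $A(e)$ are within $2N^{-1/10}$ of $\sqrt{1-T}$ times these quantiles. Since $N^{-1/10}=o(N^{-b}T)$ and $T=o(\theta)$, assumptions (a)--(c) hold with $E_0=\gamma_j$, $\rho=\rho_{\rm sc}(\gamma_j)$, and $c_0$ depending on $\kappa$. The conclusion follows because $\nu_{i'}=g\sqrt N\,e_{i'}$.

\smallskip
$\bullet$ \emph{Case} (II). By (G3), $N=(2\pi+o(1))a$. Let $u:=(h+|D_S|)^{-1/2}$. The bound $r(n)=O(n^\varepsilon)$ shows that $\|w_Q\|_\HS$ and $\|u\|_\HS$ are at most $g^{o(1)}$. By \eqref{eq:khin}, with probability $1-o(1)$,
\begin{equation}\label{eq:BC}
\|\sB\|\le g^{-0.05+o(1)},\qquad\|\sC\|^2\le g^{2+o(1)},\qquad\|\sC u\|^2\le g^{2+o(1)}/h.
\end{equation}
Then $\mathcal E_n$ holds, $\|R'\|\le g^{-0.09}$, and the inverse in \eqref{eq:eff} is $\sg_Q+O(g^{-0.02})$.

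By Lemma \ref{lem:indep}, the rows of $V_{QS}/g$ in the real basis are independent standard Gaussian vectors $x_l$. Thus
$$u\,\sC^*\sg_Q\sC\,u=\sum_l\frac{g^2}{d_l}\,(ux_l)(ux_l)^t.$$
The expectation of this matrix is $\sigma'u^2$, where $\sigma':=g^2\sum_{l\in Q}1/d_l$ satisfies $|\sigma'|\le g^{2+o(1)}$. By symmetrization and the matrix Khintchine inequality, as in \cite{Rud},
$$\E\bigl\|u(\sC^*\sg_Q\sC-\sigma')u\bigr\|\le C\sqrt{\log N}\;\E\Bigl[\max_l\frac{g\,|ux_l|}{|d_l|^{1/2}}\,\|\sC u\|\Bigr]\le\frac{g^{2+o(1)}}{\sqrt{ah}}=\frac{g^{1.99+o(1)}}h.$$
Together with \eqref{eq:BC} this shows that, with probability $1-o(1)$,
$$\bigl\|u\bigl(V^\circ+R(\mu)+\sigma'\bigr)u\bigr\|\le g^{1.991}/h\qquad\forall\,|\mu|\le h.$$
By \eqref{eq:minmax}, the eigenvalue of $D_S+V^\circ+R(\mu)$ which corresponds to an eigenvalue $d$ of $D_S$ is
\begin{equation}\label{eq:shift}
d-\sigma'+O\bigl(g^{1.991}(1+|d|/h)\bigr).
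\end{equation}
Now set
$$A(e):=\frac{D_S+V^\circ+R(ae)}a,\qquad T:=\frac{g^2N}{a^2}=(2\pi+o(1))g^{-0.1},\qquad\theta:=g^{-0.03},$$
with $E_0:=0$ and $\rho:=\pi a/N$. Then $\mathcal A(ae)/a=A(e)+\sqrt T\,W$, and (a) holds.

By (G3), the eigenvalues of $D_S$ have density $\pi+o(1)$ on $[-a,a]$ at all scales above $g^{1.95}$. In \eqref{eq:shift} the error is $O(g^{1.991})=o(aN^{-b}T)$ for $|d|\le h$, and it is $O(g^{2.011})$ for all $d$. Moreover $|\sigma'|+g^{2.011}=o(a\theta)$ and $a\theta=o(h)$. This gives (c). It also gives (b), because $\lambda_i(D_S)=0$ and $\lambda_{i+m}(D_S)\le g^{1.95}$. The conclusion follows since $\nu_{i'}=ae_{i'}$ and $N\rho/a=\pi$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:fixed} and \ref{thm:weak}]
Let $f:\R^m\to\R$ be bounded and Lipschitz. For an admissible index $j=i_n+i$, let $\Psi_j$ be the indicator of the event that $\mathcal E_n$ fails or that one of $\nu_i,\ldots,\nu_{i+m}$ does not exist. Set
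$$\Phi_j:=(1-\Psi_j)\,f\bigl(\varrho_j(\nu_{i+1}-\nu_i,\ldots,\nu_{i+m}-\nu_{i+m-1})\bigr).$$
By Lemma \ref{lem:block}, uniformly in $j$,
\begin{equation}\label{eq:means}
\E\Psi_j=o(1),\qquad\E\Phi_j=\int f\,d\GM_m+o(1).
\end{equation}
We have $\varrho_j\le M$. By Lemma \ref{lem:cutoff} and our choice of $K$, almost surely for $X$ large, the eigenvalues of $H_K$ which are of order $X$ differ from the corresponding ones of $H$ by at most $M^{-18}$. Hence Proposition \ref{prop:reduction} gives
\begin{equation}\label{eq:compare}
|f(\varrho_j\mathbf s_j)-\Phi_j|\le C\bigl(\Psi_j+\mathbf 1_{\mathcal F_{n_j}^c}+M^{-17}\bigr).
\end{equation}

Divide $(X,2X]$ into intervals $I$ of length between $M^{300}/2$ and $M^{300}$. Let $n,n'\in I$ be good with $|n-n'|>2\Lambda$. The corresponding sets $P$ are disjoint, symmetric, and contained in $\mathcal R_n$. By Lemma \ref{lem:indep}, the variables $\Phi_j,\Psi_j$ attached to $n$ are independent of those attached to $n'$. Since $r(n)\le M^3$ by (G1), the sum of $\Phi_j$ over the admissible $j$ with $n_j\in I$ has variance $O(|I|\Lambda M^6)$. The same is true for $\Psi_j$. Therefore, summing only over admissible indices,
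$$\E\sum_I\Bigl|\sum_{n_j\in I}(\Phi_j-\E\Phi_j)\Bigr|+\E\sum_I\Bigl|\sum_{n_j\in I}(\Psi_j-\E\Psi_j)\Bigr|+\E\sum_j\mathbf 1_{\mathcal F_{n_j}^c}\le CXM^{-6}.$$
By Markov's inequality, the three sums are at most $X/M$ with probability $1-O(M^{-5})$. On this event, \eqref{eq:means} and \eqref{eq:compare} control the admissible indices. By Lemma \ref{lem:good}, there are at most $C\kappa X+o(X)$ other indices with $X<n_j\le2X$. Since a single interval $I$ carries $o(X)$ indices, we conclude that
\begin{equation}\label{eq:final}
\sup_{X<Y\le2X}\Bigl|\sum_{X<n_j\le Y}\Bigl(f(\varrho_j\mathbf s_j)-\int f\,d\GM_m\Bigr)\Bigr|\le C\kappa X+o(X).
\end{equation}

In case (II) we take $X=J/\pi$ and let $\kappa\to0$. This proves Theorem \ref{thm:weak}.

In case (I) we take $X=2^p$. Then $M^{-5}=O(p^{-5})$ is summable, so almost surely \eqref{eq:final} holds for all large $p$. We sum over the dyadic blocks and let $\kappa\to0$ along a sequence. Using a countable convergence-determining family of functions $f$, we obtain Theorem \ref{thm:fixed}.
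\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ratio}]
The first statement follows from the case $m=2$ and the continuous mapping theorem, because $\GM_2$ is carried by $(0,\infty)^2$. The second one follows from the case $m=1$, from \eqref{eq:unfold}, and from \eqref{eq:typical}.
\end{proof}

\section{Deformed Gaussian matrices: proof of Theorem \ref{thm:matrix}}\label{sect:matrix}

Throughout this section $\varepsilon:=b/10$ and $\eta_*:=N^{-1+\varepsilon}$. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-p})$ for every $p$. We shall use the elementary bound
\begin{equation}\label{eq:abs}
\frac1{|x|+\eta}\le C\int_\eta^{10}\frac{dy}{x^2+y^2}\qquad\text{for }|x|\le10,\ 0<\eta\le5.
\end{equation}
Together with (a) and (c), it shows that $|\mm_{A(e)}|\le C\log N$ on the set
$$\mathcal O:=\bigl\{\omega:\ |\Re\omega-E_0|\le\theta,\ N^{-b}T\le\Im\omega\le20\bigr\}.$$

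\subsection{A local law}
The next lemma is proved by the method of \cite{vSW}. The missing blocks only add an error term to It\^o's formula.

\begin{lem}\label{lem:local}
Let $s\in[T/2,T]$. With overwhelming probability the following holds for all $e$ and all $z=E+i\eta$ with $|E-E_0|\le\theta/2$ and $\eta_*\le\eta\le10$. The resolvent $G$ of $A(e)+\sqrt s\,W$ and $\mm:=N^{-1}\Tr G$ satisfy
$$\frac{c_0}2\le\Im\mm(z)\le\frac2{c_0},\qquad\max_x\Im G_{xx}(z)\le\frac CT,$$
and $\Im\mm(z)=\pi\rho+o(1)$ if $\eta\le T$.
\end{lem}

\begin{proof}
By (a) and a union bound over a fine net, it is enough to consider one matrix $A=A(e)$. Let $(B_v)_{0\le v\le s}$ be a matrix Brownian motion such that $B_v$ has the law of $\sqrt v\,W$. Set $G_v(z):=(A+B_v-z)^{-1}$ and $\mm_v:=N^{-1}\Tr G_v$. It\^o's formula gives
$$dG=-G\,dB\,G+\mm\,G^2\,dv+N^{-1}\bigl(G^3-G\,\mathcal D[G]\,G\bigr)\,dv.$$
Here $\mathcal D[G]$ is block diagonal, and its blocks are $G_\beta+(\Tr G_\beta){\rm Id}$, where $G_\beta$ runs over the diagonal blocks of $G$. In particular $\|\mathcal D[G]\|\le3/\Im z$.

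Given $z_0$, let $z_v$ solve $\dot z_v=-\mm_v(z_v)$, and stop it when $\eta_v:=\Im z_v$ reaches $\eta_*/2$. Since $\partial_zG=G^2$, the term $\mm\,G^2$ disappears from the differential of $G_v(z_v)$. Note also that $d\eta_v=-\Im\mm_v(z_v)\,dv$.

We use the identity $GG^*=\Im G/\eta$. The drift of $\mm_v(z_v)$ is bounded by $4\Im\mm_v/(N\eta_v^2)$, and its quadratic variation grows at rate at most $2\Im\mm_v/(N^2\eta_v^3)$. Integrating with respect to $\eta_v$, the total drift is $O(N^{-\varepsilon})$ and the total quadratic variation is $O(N^{-2\varepsilon})$. By the exponential martingale inequality, with overwhelming probability,
\begin{equation}\label{eq:char1}
\sup_v|\mm_v(z_v)-\mm_A(z_0)|\le N^{-\varepsilon/2}.
\end{equation}

Assume now that $\Im\mm_A(z_0)\ge c_0/2$, and set $y_v:=\Im(G_v)_{xx}(z_v)$, so that $y_0\le1/\eta_0$. The drift of $y_v$ is bounded by $4y_v/(N\eta_v^2)$, and its quadratic variation grows at rate at most $2y_v^2/(N\eta_v^2)$. We stop the process when $y_v$ reaches $2/\eta_0$ or when $\Im\mm_v(z_v)$ reaches $c_0/4$. Before that time $dv\le4|d\eta_v|/c_0$. Hence the total drift is $O(N^{-\varepsilon}/\eta_0)$ and the total quadratic variation is $O(N^{-\varepsilon}/\eta_0^2)$. Using also \eqref{eq:char1}, we get with overwhelming probability
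\begin{equation}\label{eq:char2}
\sup_v\,\max_x\,\Im(G_v)_{xx}(z_v)\le2/\eta_0.
\end{equation}

We apply these bounds to all $z_0$ in an $N^{-p}$-net of $\{|z_0|\le2N,\ \Im z_0\ge\eta_*\}$, with $p$ large. Since $|\partial_z\mm_v|\le\Im\mm_v/\Im z$, Gronwall's lemma shows that two nearby characteristics separate by at most a fixed power of $N$. Thus \eqref{eq:char1} and \eqref{eq:char2} hold simultaneously for all such $z_0$, up to a factor $2$, as long as $\eta_v\ge\eta_*$.

Let $z$ be as in the statement. Solving the equation backwards from $z_s=z$ increases the imaginary part, and produces a starting point $\omega=\omega(z)$ with $|\omega-z|\le s/\eta$. This point depends continuously on $z$, and by \eqref{eq:char1}
\begin{equation}\label{eq:subord}
\mm_s(z)=\mm_A(\omega)+O(N^{-\varepsilon/2}),\qquad\omega=z+s\,\mm_A(\omega)+O(TN^{-\varepsilon/2}).
\end{equation}
For $\eta=10$ we have $\omega\in\mathcal O$. Whenever $\omega\in\mathcal O$, the second relation and (c) give
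$$|\omega-z|\le CT\log N=o(\theta),\qquad c_0T/4\le\Im\omega\le\eta+CT,$$
so that $\omega$ lies in the interior of $\mathcal O$. By continuity, $\omega$ stays in $\mathcal O$ as $\eta$ decreases to $\eta_*$. The lemma now follows from (c), \eqref{eq:subord} and \eqref{eq:char2}.
\end{proof}

\subsection{Comparison with the GOE}
We use the following form of the gap universality theorem of Landon and Yau \cite{LY}.

\begin{thm}\label{thm:LY}
Let $A'$ be a deterministic real symmetric matrix of bounded norm. Assume that $\Im\mm_{A'}(E+i\eta)$ is bounded above and below by positive constants for $|E-E_0|\le\theta'$ and $\ell\le\eta\le10$, where
$$\ell\ge N^{-1},\qquad N^\varepsilon\ell\le t\le N^{-\varepsilon}\theta'^2,\qquad\theta'\le N^{-\varepsilon}.$$
Let $\rho_t$ be the density of the free convolution of the spectral measure of $A'$ with the semicircle law of variance $t$, and let $\gamma$ be its quantile of order $i/N$. If $|\gamma-E_0|<\theta'/2$, then $\rho_t(\gamma)$ is bounded above and below. Moreover, the $m$ gaps which follow the $i$-th eigenvalue of $A'+\sqrt t\,{\rm GOE}$, multiplied by $N\rho_t(\gamma)$, converge in law to $\GM_m$.
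\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:matrix}]
With overwhelming probability $\|\sqrt T\,W\|\le3\sqrt T=o(\theta)$. On this event, by (a) and (b), each map $e\mapsto\lambda_{i'}(A(e)+\sqrt T\,W)$ is a contraction of $[E_0-\theta,E_0+\theta]$. This gives the existence and uniqueness of $e_{i'}$.

\smallskip
$\bullet$ \emph{Choice of a reference energy.} Set $t:=N^{-1+2\varepsilon}$ and write
$$\sqrt T\,W=\sqrt{T-t}\,W'+\sqrt t\,W'',\qquad A'(e):=A(e)+\sqrt{T-t}\,W',$$
where $W',W''$ are independent copies of $W$. We may assume that $\|W'\|\le3$ and that $A'(e)$ satisfies the conclusion of Lemma \ref{lem:local} for all $e$. Let $e_*$ be the fixed point of the contraction
$$e\mapsto\E\bigl[\lambda_i\bigl(A'(e)+\sqrt t\,W''\bigr)\,\big|\,W'\bigr].$$
It depends only on $W'$, and $|e_*-E_0|\le\theta/5$. Define
$$\hat A:=A'(e_*)+\sqrt t\,W''=A(e_*)+\sqrt T\,W.$$
By the Gaussian Poincar\'e inequality, the conditional variance of $\lambda_i(\hat A)$ given $W'$ is at most $2t/N$. Hence, with probability $1-o(1)$,
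\begin{equation}\label{eq:near}
|\lambda_i(\hat A)-e_*|\le N^{-1+2\varepsilon}.
\end{equation}

\smallskip
$\bullet$ \emph{Adding the diagonal blocks.} Let $\Xi$ be an independent block diagonal Gaussian matrix such that $\sqrt t\,W''+\Xi$ is $\sqrt t$ times a GOE matrix. Conditionally on $W'$, we apply Theorem \ref{thm:LY} to $A'(e_*)$ with $\ell=\eta_*$ and $\theta'=\theta/2$. The quantile $\gamma$ is within $2\sqrt t$ of $\lambda_i(A'(e_*))$, so $|\gamma-E_0|<\theta/4$.

The Stieltjes transform $\hat\mm$ of $\rho_t$ satisfies $\hat\mm(\gamma)=\mm_{A'(e_*)}(\gamma+t\hat\mm(\gamma))$ and $|\hat\mm|\le t^{-1/2}$, see \cite{Bia}. The point $\gamma+t\hat\mm(\gamma)$ has imaginary part of order $t$. Thus Lemma \ref{lem:local} gives $\rho_t(\gamma)=\rho+o(1)$. We conclude that
\begin{equation}\label{eq:goe}
N\rho\,\bigl(\lambda_{i'+1}(\hat A+\Xi)-\lambda_{i'}(\hat A+\Xi)\bigr)_{i\le i'<i+m}\quad\text{converges in law to }\GM_m.
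\end{equation}

\smallskip
$\bullet$ \emph{Removing the diagonal blocks.} Let $u:=(|\hat A-e_*|+\eta_*)^{-1/2}$. Since Lemma \ref{lem:local} is uniform in $e$, it applies to $\hat A$. Together with \eqref{eq:abs} it gives $(u^2)_{xx}\le C\log N/T$ for all $x$, with overwhelming probability. As $\Xi$ is independent of $(W',W'')$, on this event
$$\E\bigl[\|u\Xi u\|_\HS^2\,\big|\,W',W''\bigr]\le\frac{4t}N\sum_x\bigl((u^2)_{xx}\bigr)^2\le\frac{Ct\log^2N}{T^2}\le N^{-3/4}.$$
So $\|u\Xi u\|\le N^{-1/3}$ with probability $1-o(1)$. By \eqref{eq:minmax},
$$|\lambda_{i'}(\hat A+\Xi)-\lambda_{i'}(\hat A)|\le N^{-1/3}\bigl(|\lambda_{i'}(\hat A)-e_*|+\eta_*\bigr)\qquad\forall\,i'.$$
We combine this with \eqref{eq:near} and with the tightness contained in \eqref{eq:goe}. With probability $1-o(1)$, for $i\le i'\le i+m$, we get
$$|\lambda_{i'}(\hat A)-e_*|\le2N^{-1+2\varepsilon},\qquad|\lambda_{i'}(\hat A+\Xi)-\lambda_{i'}(\hat A)|=o(1/N).$$

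\smallskip
$\bullet$ \emph{Conclusion.} By (a) and the definition of $e_{i'}$, we have $|e_{i'}-\lambda_{i'}(\hat A)|\le N^{-b}|e_{i'}-e_*|$. Therefore
$$|e_{i'}-\lambda_{i'}(\hat A)|\le2N^{-b}|\lambda_{i'}(\hat A)-e_*|\le4N^{-1-b+2\varepsilon}=o(1/N),$$
and the theorem follows from \eqref{eq:goe}.
\end{proof}

\section{Appendix: Removal of the cutoff}\label{sect:app}

We recall the construction of $H$ through the exponential transformation of \cite{HL}, in the version for quadratic forms of \cite{MZ}. We keep track of the dependence on $g$ and $K$.

\begin{lem}\label{lem:cutoff}
There is an almost surely finite random constant $C$ with the following property. For all $g>0$, all $j$, and all powers of two $K$ with $e^{C(1+g)}K^{-1/5}\le1$,
$$|\lambda_j(H)-\lambda_j(H_K)|\le e^{C(1+g)}K^{-1/5}\bigl(1+|\lambda_j(H_K)|\bigr).$$
\end{lem}

\begin{proof}
Let $Y_K:=-\sum_{0<|q|\le K}|q|^{-2}\xi_qe^{iq\cdot x}$, so that $g\Delta Y_K=V_K$. Set $Z_K:=|\nabla Y_K|^2-\E|\nabla Y_K|^2$. For $\psi=e^{gY_K}v$, an integration by parts gives
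$$\langle\psi,H_K\psi\rangle=\mathfrak q_K(v):=\int e^{2gY_K}\bigl(|\nabla v|^2-g^2Z_K|v|^2\bigr),\qquad\|\psi\|_{L^2}^2=\mathfrak n_K(v):=\int e^{2gY_K}|v|^2.$$

Let $K'>K$. The Gaussian field $(-\Delta)^{3/8}(Y_{K'}-Y_K)$ has pointwise variance $O(K^{-1/2})$. By Gaussian moment bounds and the Sobolev embedding, $\E\|Y_{K'}-Y_K\|_{C^{1/2}}^2\le CK^{-1/2}$. By Wick's formula, the $p$-th Fourier coefficient of $Z_{K'}-Z_K$ has variance at most
$$2\sum_{q\ne0,p;\ |q|\vee|p-q|>K}|q|^{-2}|p-q|^{-2}\le\frac{C\log(2+|p|)}{(K+|p|)^2}.$$
Hence $\E\|Z_{K'}-Z_K\|_{H^{-1/4}}^2\le CK^{-1/2}\log K$. By the Borel--Cantelli lemma, along the powers of two, $(Y_K,Z_K)$ converges almost surely in $C^{1/2}\times H^{-1/4}$, at rate $O(K^{-1/5})$.

The Sobolev product rule gives
$$\Bigl|\int\phi\,Z\,|v|^2\Bigr|\le C\|\phi\|_{C^{1/2}}\|Z\|_{H^{-1/4}}\|v\|_{H^{3/4}}^2.$$
Thus $\mathfrak q_K$ and $\mathfrak n_K$ converge to forms $\mathfrak q$ and $\mathfrak n$ on $H^1$, which define the operator $H$. We interpolate $H^{3/4}$ between $L^2$ and $H^1$. With $\beta:=e^{C_1(1+g)}$ and $C_1$ a large random constant, we find
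$$\mathfrak q_K(v)+\beta\,\mathfrak n_K(v)\ge\beta^{-1}\|v\|_{H^1}^2,\qquad\mathfrak n_K(v)\ge\beta^{-1}\|v\|_{L^2}^2,$$
$$|\mathfrak q(v)-\mathfrak q_K(v)|\le\beta K^{-1/5}\|v\|_{H^1}^2,\qquad|\mathfrak n(v)-\mathfrak n_K(v)|\le\beta K^{-1/5}\|v\|_{L^2}^2.$$
So the ratios $(\mathfrak q+\beta\mathfrak n)/(\mathfrak q_K+\beta\mathfrak n_K)$ and $\mathfrak n/\mathfrak n_K$ are both $1+O(\beta^3K^{-1/5})$. By the min-max principle, the same is true for $(\lambda_j(H)+\beta)/(\lambda_j(H_K)+\beta)$, which proves the lemma.
\end{proof}

\end{document}
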